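\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ax}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathbf M}

\begin{document}
\title{Margulis asymptotics for word metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated acylindrically hyperbolic group, for example a mapping class group. For every finite generating set of $G$ we determine the asymptotics of the number of elements and of the number of conjugacy classes of word length $n$, with a power saving error term.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{mapping class group} ${\rm Mod}(\Sigma)$ of a surface of genus $g$ with $m$ punctures, $3g-3+m\geq 2$, is not word hyperbolic, but it behaves like a hyperbolic group in many respects. The usual explanation is that the curve graph of $\Sigma$ is hyperbolic \cite{MM99} and that the action on it is acylindrical \cite{Bo08}. A group which is not virtually cyclic and acts acylindrically and with unbounded orbits on a hyperbolic geodesic space is called \emph{acylindrically hyperbolic} \cite{O16}. Further examples are the groups ${\rm Out}(F_k)$ for $k\geq 2$ and the non-elementary relatively hyperbolic groups.

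Fix a finite symmetric generating set of such a group $G$. Let $s_n$ be the number of elements of word length $n$, and let $N_n$ be the number of conjugacy classes whose shortest elements have word length $n$. The \emph{growth rate} $\lambda=\lim s_n^{1/n}$ is bigger than one.

If $G$ is hyperbolic, then $\sum s_nz^n$ is a rational function \cite{Ca84} and $s_n$ is comparable to $\lambda^n$ \cite{Co93}. Together these facts yield precise asymptotics for $s_n$ (compare \cite{CF10}). The growth of conjugacy classes in this case was estimated in \cite{CK02}. Yang \cite{Y19} and Gekhtman and Yang \cite{GY22} determined the order of growth of elements and of conjugacy classes, up to bounded factors, whenever the Cayley graph admits a strongly contracting element. This hypothesis may depend on the generating set, and pseudo-Anosov elements need not satisfy it \cite{RV21}. Without it, Choi \cite{Ch24} proved that pseudo-Anosov elements are generic. Recently Ding and Yang \cite{DY26} established growth gaps and exponential genericity for acylindrically hyperbolic groups, together with estimates for the number of conjugacy classes. As far as we know, precise asymptotics for $s_n$ or $N_n$ were not available for any generating set of a mapping class group of large genus.

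The purpose of this paper is to obtain such asymptotics for all these groups and all generating sets. The formula for $N_n$ is the analogue of Margulis' formula for periodic orbits of Anosov flows \cite{Mar04}. We prove

\begin{theo}
For every finitely generated acylindrically hyperbolic group and every finite symmetric generating set there is a number $\kappa>0$ with the following properties.
\begin{enumerate}
\item There is a periodic function $a:\Z\to[1,\infty)$ such that
\[s_n=a(n)\lambda^n+O(\lambda^ne^{-\kappa n}).\]
\item There are a finite set $J\ni 0$ of nonnegative rational numbers and periodic functions $c_j:\Z\to[0,\infty)$ $(j\in J)$, with $c_0\not\equiv 0$, such that
\[N_n=\sum_{j\in J}c_j(n)\frac{\lambda^n}{n-j}+O(\lambda^ne^{-\kappa n}).\]
\end{enumerate}
\end{theo}

In particular, there are positive periodic functions $\bar a,\bar c$ such that the ball of radius $n$ contains asymptotically $\bar a(n)\lambda^n$ elements and meets asymptotically $\bar c(n)\lambda^n/n$ conjugacy classes. For ${\rm Mod}(\Sigma)$, the second formula also counts pseudo-Anosov conjugacy classes. The periodic functions cannot be replaced by constants, as $\Z/2*\Z/3$ with its standard generators shows. The growth series need not be rational: consider $H*\Z$ where $H$ has intermediate growth. We do not decide whether it is rational for mapping class groups, a question raised in \cite{F06}.

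Our starting point is Hamenst\"adt's version of Margulis' argument for the Teichm\"uller flow \cite{H13}. That flow is not uniformly hyperbolic. Her idea is that this does not matter along orbits which make definite progress in the curve graph: there the curve graph provides the contraction and the closing lemma needed for counting, and almost every orbit is of this kind. We apply this idea to geodesics in the Cayley graph. At a place from which a word geodesic makes linear progress in an auxiliary hyperbolic graph, its past and its future interact through only finitely many data. This replaces the local product structure. Such places occur with exponentially decaying gaps, and the resulting renewal structure replaces mixing.

Several other ingredients have a history. The use of acylindricity in Section 2 follows \cite{MS20}. The insertion argument in Section 3 is of the kind used in \cite{Y19,FS23,DY26}, and we claim no novelty for the growth gap proved there. The types in Section 4 are modelled on Cannon's cone types \cite{Ca84}, and the cuts on the renewal theory of self-avoiding walks \cite{Ke63,CIV03}. The equivalence classes in Section 5 are a discrete version of the static classes of Aubry--Mather theory \cite{Man97}.

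Section 2 contains the geometric estimates, and Section 3 shows that few elements make little progress. In Section 4 we construct the renewal structure and prove the first part of the theorem. Section 5 distributes a canonical weight over each conjugacy class. These weights are summed in Section 6, which proves the second part.

\section{Word geodesics and quasi-trees}

Let $G$ be as in the theorem, with generating set $S$. Let $d$ be the word metric, $|g|=d(1,g)$, and let $B(x,r)$ and $B(r)=B(1,r)$ be the closed balls for $d$. Write $|[g]|$ for the minimal length of a conjugate of $g$. The number of letters of a word $w$ is $\ell(w)$, and $w$ also denotes the element it represents. A \emph{path} is a map $t\mapsto p_t$ from an interval of $\Z$ to $G$ with $p_t^{-1}p_{t+1}\in S$. Its length is $\ell(p)$. The letters $C,\kappa$ denote positive constants which may change from line to line.

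By a theorem of Balasubramanya \cite{Ba17}, $G$ has a generating set, in general infinite, whose Cayley graph is an unbounded quasi-tree on which $G$ acts acylindrically. Let $\rho$ be the corresponding left invariant metric on $G$, and put $\|g\|=\rho(1,g)$. Acylindricity means that for every $r$ there are $D,N$ such that, whenever $\rho(x,y)\geq D$, at most $N$ elements move both $x$ and $y$ by at most $r$ for $\rho$. By a theorem of Kerr \cite{Ker23}, a quasi-tree is isometric to a tree up to an additive error. Thus there are a real tree $\T$, a map $\pi:G\to\T$ and a number $\Delta$ with
\[|d_\T(\pi x,\pi y)-\rho(x,y)|\leq\Delta\quad(x,y\in G).\]
The map $\pi$ is not equivariant. Fix $K\geq 1$ with $\|s\|+\Delta\leq K$ for all $s\in S$.

The \emph{chord} of a finite path $p$ is the segment in $\T$ between the images of its endpoints. Joining the images of consecutive vertices by segments gives a curve which covers the chord. For a point $z$ on the chord, let $p(z)$ be the last vertex of $p$ not later than the first visit of this curve to $z$. Then $d_\T(\pi p(z),z)\leq K$, and $p(z)$ moves monotonically along $p$ as $z$ moves along the chord. The \emph{overlap} of two segments in $\T$ is the length of their intersection.

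\begin{lemma}\label{acyl}
For every $r$ there are $D,N$ with the following property. If $\|f\|\geq D$ and $y,z\in\T$, then at most $N$ elements $g$ satisfy $d_\T(\pi g,y)\leq r$ and $d_\T(\pi(gf),z)\leq r$.
\end{lemma}
\begin{proof}
If $g_0$ and $g$ are such elements, then $gg_0^{-1}$ moves $g_0$ and $g_0f$ by at most $2r+\Delta$ for $\rho$.
\end{proof}

The next lemma turns information in $\T$ into information on the word metric.

\begin{lemma}\label{overlap}
For every $\eta>0$ there is an integer $R\geq 1$ with the following property. If the chords of two paths $p,q$ have overlap bigger than $\eta(\ell(p)+\ell(q))+R$, then $d(x,y)\leq R$ for some vertex $x$ of $p$ and some vertex $y$ of $q$.
\end{lemma}
\begin{proof}
Take $D$ from Lemma \ref{acyl} for $r=2K+2\Delta$, and put $D_1=D+2K+\Delta$. If $R\geq D_1$, then the two chords share consecutive points $z_0,\dots,z_k$, at distance $D_1$ from one to the next, with $kD_1>\eta(\ell(p)+\ell(q))$. By monotonicity there is some $l$ such that
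\[p(z_l)=x,\quad p(z_{l+1})=xu,\quad q(z_l)=y,\quad q(z_{l+1})=yv\]
with $|u|,|v|\leq D_1/\eta$. Then $\|v\|\geq D$, and $g=x^{-1}y$ satisfies $d_\T(\pi g,\pi 1)\leq r$ and $d_\T(\pi(gv),\pi u)\leq r$. There are finitely many pairs $(u,v)$, and by Lemma \ref{acyl} each of them allows finitely many $g$. So $|g|$ is bounded in terms of $\eta$.
\end{proof}

\begin{lemma}\label{additive}
For every $\eta>0$ there is $C_\eta$ such that for every geodesic word $w=w_1\cdots w_k$,
\[\sum_i\|w_i\|\leq\|w\|+\eta\,\ell(w)+C_\eta k.\]
\end{lemma}
\begin{proof}
Let $z_i=\pi(w_1\cdots w_i)$ and $\sigma_i=[z_{i-1},z_i]$. One passes from $[z_0,z_{i-1}]$ to $[z_0,z_i]$ by deleting a terminal arc and attaching a new one, and the union of these two arcs is $\sigma_i$. The deleted arc splits into arcs $I\subset\sigma_j\cap\sigma_i$ with $j<i$, according to the step $j$ at which they were attached. Each arc $I$ either exhausts what is left from step $j$, or it is the last one deleted at step $i$. Hence there are at most $2k$ such arcs. Those which belong to a given step have disjoint interiors, and
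\[\sum_i|\sigma_i|=d_\T(z_0,z_k)+2\sum_I|I|.\]

The endpoints of $I$ determine a subpath $p_I$ of $w_j$ and a subpath $q_I$ of $w_i$. By monotonicity, the lengths of all these subpaths add up to at most $\ell(w)$. Take $R$ from Lemma \ref{overlap} for $\eta/2$, and delete the last $R+1$ edges of $p_I$. (If there are fewer edges, then $|I|\leq K(R+3)$.) As $w$ is geodesic, the remaining path has distance bigger than $R$ from $q_I$. The chords of these two paths have overlap at least $|I|-K(R+3)$. Therefore
\[|I|\leq\tfrac\eta2(\ell(p_I)+\ell(q_I))+R+K(R+3).\]
Summing over $I$ proves the lemma.
\end{proof}

\begin{definition}
Let $0<c\leq 1\leq Q$. A time $t$ is \emph{$(c,Q)$-straight} for a path $p$ if $\rho(p_i,p_j)\geq c(j-i)-Q$ for all $i\leq t\leq j$.
\end{definition}

The next three lemmas hold for every sufficiently large number $A=A(c)$. It is important that $A$ does not depend on $Q$.

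\begin{lemma}\label{align}
Assume that $\rho(p_0,p_i)\geq c|i|-Q$ for all $i$, and that $d(p_i,p_j)\geq j-i-Q$ whenever $-AQ\leq i\leq 0\leq j\leq AQ$. Then for all $i\leq 0\leq j$, the chords of $p|_{[i,0]}$ and $p|_{[0,j]}$ have overlap at most $AQ$. Moreover, $0$ is $(c,AQ)$-straight.
\end{lemma}
\begin{proof}
Take $R$ from Lemma \ref{overlap} for $\eta=c/16$. Let $s=A_0Q$, where $A_0$ is large in terms of $c$, and suppose that the overlap is at least $2s$. Consider the common arc at distance between $s$ and $2s$ from $\pi p_0$. It determines a subpath of $p$ on each side of time $0$, and all times $t$ of these subpaths satisfy $s/K-1\leq|t|\leq 4s/c$. Their chords have overlap at least $s-2K>\eta\cdot 8s/c+R$. By Lemma \ref{overlap} there are times $i'<0<j'$ in $[-4s/c,4s/c]$ with $d(p_{i'},p_{j'})\leq R$ and $j'-i'\geq 2s/K-2>R+Q$. This contradicts the assumption if $A\geq 4A_0/c$. So the overlap is less than $2s$, and $\rho(p_i,p_j)\geq c(j-i)-2Q-4s-3\Delta$.
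\end{proof}

\begin{lemma}\label{pass}
Let $0$ be $(c,Q)$-straight for $p$, let $i\leq 0\leq j$, and let $\gamma$ be a word geodesic from $B(p_i,r)$ to $B(p_j,r)$. Then $\gamma$ meets $B(p_0,A(Q+r))$. If $\min\{-i,j\}\geq A(Q+r)$, then $\gamma$ meets $B(p_0,AQ)$.
\end{lemma}
\begin{proof}
Take $R$ from Lemma \ref{overlap} for $\eta=c/4$, and put $R'=\max\{R,r\}$. Let $i'$ be the largest time in $[i,0]$ with $d(p_{i'},\gamma)\leq R$, and put $i'=i$ if there is none. Define $j'\in[0,j]$ symmetrically. If $i'=0$ or $j'=0$, both assertions are clear.

Otherwise let $m=j'-i'$. The path $p|_{[i'+1,j'-1]}$ has distance bigger than $R$ from $\gamma$. There is a subpath of $\gamma$ with endpoints within $R'$ of $p_{i'}$ and $p_{j'}$, and its length is at most $m+2R'$. The chords of these two paths have overlap at least $cm-Q-\Delta-2K(R'+2)$. By Lemma \ref{overlap}, this is at most $\frac c4(2m+2R')+R$. Hence $m\leq A_0(Q+R')$ with $A_0$ depending only on $c$, and $\gamma$ passes within $m+R'$ of $p_0$.

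Under the second assumption, the bound for $m$ shows that $i'\neq i$ and $j'\neq j$. Then the argument can be repeated with $R$ in place of $R'$.
\end{proof}

A biinfinite path $p$ is \emph{$g$-periodic} with period $m\geq 1$ if $p_{t+m}=gp_t$ for all $t$.

\begin{lemma}\label{minimal}
If $0$ is $(c,Q)$-straight for a $g$-periodic path $p$, then $d(y,gy)=|[g]|$ for some $y\in B(p_0,AQ)$.
\end{lemma}
\begin{proof}
Choose $z$ with $d(z,gz)=|[g]|$, and note that $0<|[g]|\leq m$. Let $q$ be the $g$-periodic path which extends a geodesic from $z$ to $gz$. Every vertex $y$ of $q$ satisfies $d(y,gy)=|[g]|$, and $q$ is geodesic between $y$ and $gy$.

The path $p|_{[-km,km]}$ and the part of $q$ between $g^{-k}z$ and $g^kz$ have total length at most $4km$. Their chords have overlap at least $2ckm-C$, with $C$ independent of $k$. Apply Lemma \ref{overlap} with $\eta=c/4$ and $k$ large. It gives a vertex $y$ of $q$ within distance $R=R(c)$ of some $p_i$. By periodicity we may assume $-m\leq i\leq 0$. Now apply Lemma \ref{pass} to the part of $q$ between $y$ and $gy$, and enlarge $A$.
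\end{proof}

\section{A growth gap}

In this section we show that $\|g\|$ is comparable to $|g|$ for all but exponentially few $g$. The tool is an insertion map with small fibres.

\begin{lemma}\label{insertion}
There is an integer $L\geq 1$ such that for every $k\geq 1$ there is a map $\Psi:G^{k+1}\to G$ with
\[|\Psi(g_0,\dots,g_k)|\leq\sum_i|g_i|+Lk,\qquad\|\Psi(g_0,\dots,g_k)\|\leq\sum_i\|g_i\|+Lk,\]
and $\#\Psi^{-1}(h)\leq(L(\|h\|+1)/k)^k$ for all $h$.
\end{lemma}
\begin{proof}
By Theorem 1.1 of \cite{O16}, $G$ contains three elements which are loxodromic for $\rho$ and have pairwise disjoint sets of fixed points at infinity. Let $F$ be the set of their $l$-th powers. The Gromov products at $1$ of distinct elements of $F$, and of their inverses, are bounded independently of $l$. So there is $E$, independent of $l$, such that for given $g,g'$ each of the inequalities
\begin{equation}\label{ext}
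\|gf\|\geq\|g\|+\|f\|-E,\qquad\|fg'\|\geq\|f\|+\|g'\|-E
\end{equation}
fails for at most one $f\in F$.

Put $h_0=g_0$ and $h_{i+1}=h_if_{i+1}g_{i+1}$, where $f_{i+1}\in F$ satisfies (\ref{ext}) for $g=h_i$ and $g'=g_{i+1}$. Define $\Psi(g_0,\dots,g_k)=h_k$. The two length bounds are clear.

Root $\T$ at $\pi 1$ and call the distance from the root the height. Write $x_i=\pi h_i$, $y_i=\pi(h_if_{i+1})$ and $E_1=E+3\Delta$. By (\ref{ext}), the segment $[x_i,y_i]$ descends by at most $E_1$ and then ascends. For large $l$ it ascends by more than $3E_1+1$. Then (\ref{ext}) shows that $[y_i,x_{i+1}]$ also descends by at most $E_1$. Consequently the height of $x_i$ increases by at least one at each step, and $x_i,y_i$ lie within $2E_1$ of $[\pi1,\pi h_k]$. Moreover, their heights differ by $\|f_{i+1}\|$ up to an error of $2E_1+\Delta$.

Thus $h=h_k$, the element $f_{i+1}$ and the integer part of the height of $x_i$ locate both $x_i$ and $y_i$ up to an error independent of $l$. For large $l$, Lemma \ref{acyl} leaves at most $N$ possibilities for $h_i$. The integer parts of the heights of $x_0,\dots,x_{k-1}$ form a strictly increasing sequence in $[0,\|h\|+\Delta]$. As the $h_i$ and $f_i$ determine the $g_i$, we get $\#\Psi^{-1}(h)\leq(3N)^k\bigl(e(\|h\|+\Delta+1)/k\bigr)^k$.
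\end{proof}

\begin{proposition}\label{gap}
There is $\epsilon\in(0,1)$ such that the number of $g$ with $|g|=n$ and $\|g\|\leq\epsilon n$ is $O(\lambda^ne^{-\kappa n})$.
\end{proposition}
\begin{proof}
Define $\epsilon$ by $3L\epsilon\lambda^L=1/2$, and let $Z_n$ be the set in question. Put $k=\lfloor\delta n\rfloor$ for a small $\delta>0$. Choose a geodesic word for each $g\in Z_n$ and subdivide it at $k$ positions in all possible ways. This produces at least $\#Z_n\,(n/k)^k$ distinct tuples $(g_0,\dots,g_k)$. By Lemma \ref{additive}, their images $h$ under $\Psi$ satisfy
\[\|h\|+1\leq 2\epsilon n+C_\epsilon(k+1)+Lk+1\leq 3\epsilon n\]
if $\delta$ is small and $n$ is large. Hence Lemma \ref{insertion} gives
\[\#Z_n\leq\#B(n+Lk)\,(3L\epsilon)^k=\lambda^{n+o(n)}2^{-k}.\qedhere\]
\end{proof}

\section{Cuts and types}

Order $S$. A word is \emph{normal} if it is geodesic and comes first lexicographically among the geodesic words for the same element. Every element has exactly one normal word, and subwords of normal words are normal.

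Put $\theta=\epsilon/4K$ and $\eta=\theta\epsilon/8$, and fix an integer $M\geq 2C_\eta/\eta$. We read a word from the left in \emph{blocks} of $M$ letters, ignoring a final remainder of fewer than $M$ letters. A \emph{block word} is a word without remainder. A block $\beta$ is \emph{fast} if $\|\beta\|\geq\epsilon M/2$. Give fast blocks the score $1$ and all other blocks the score $-\theta$. The score of a sequence of blocks is the sum of their scores.

A word is \emph{forward good} if every initial sequence of its blocks has score at least $-1$. A block word is \emph{backward good} if the same holds for every terminal sequence. If $v$ is a block word, $\beta$ is a fast block and $v,v'$ are both forward good, then so is $v\beta v'$. The same is true for backward good words. We call this the \emph{nesting property}.

\begin{lemma}\label{progress}
There are $c\in(0,\epsilon]$ and $C_0\geq 1$ such that $\|v\|\geq c\,\ell(v)-C_0$ whenever $v$ is a prefix of a forward good normal word or a suffix of a backward good normal word.
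\end{lemma}
\begin{proof}
We may assume that $v$ consists of $k$ full blocks. At least $\theta k/2-1$ of them are fast. By Lemma \ref{additive},
\[\|v\|\geq(\theta k/2-1)\epsilon M/2-\eta kM-C_\eta k\geq\eta kM/2-\epsilon M/2.\qedhere\]
\end{proof}

A \emph{cut} of a word $w$ is a fast block $\beta$ of $w=v\beta v'$ such that $v$ is backward good and $v'$ is forward good. The position of the end of $\beta$ is a \emph{cut time}.

\begin{lemma}\label{cuts}
Let $w=v_0\beta_1v_1\cdots\beta_mv_m$, where $m\geq 1$, the $\beta_i$ are fast blocks and $v_0,\dots,v_{m-1}$ are block words. The $\beta_i$ are precisely the cuts of $w$ if and only if $v_0,\dots,v_{m-1}$ are backward good, $v_1,\dots,v_m$ are forward good, and none of the words $v_i$ has a cut.
\end{lemma}
\begin{proof}
By nesting, the two goodness conditions hold if and only if every $\beta_i$ is a cut of $w$. Assume that they hold. A cut of $w$ which lies in $v_i$ is clearly a cut of $v_i$. Conversely, a cut of $v_i$ is a cut of $w$, again by nesting.
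\end{proof}

\begin{lemma}\label{massgap}
The number of normal words of length $n$ without a cut is $O(\lambda^ne^{-\kappa n})$.
\end{lemma}
\begin{proof}
It suffices to consider a block word $v$ with $k$ blocks. As $v$ has no cut, each of its fast blocks lies in an interval of blocks with negative score. In such an interval, the proportion of fast blocks is less than $\theta$. A minimal cover of the fast blocks by these intervals covers no block more than twice. So there are at most $2\theta k$ fast blocks, and
\[\|v\|\leq 2\theta k\cdot KM+k\epsilon M/2=\epsilon\,\ell(v).\]
Now apply Proposition \ref{gap}.
\end{proof}

We introduce three sets of normal words, called \emph{pieces}. The set $\PP_-$ consists of the normal words $v\beta$ where $\beta$ is fast and $v$ is backward good and has no cut. The subset $\PP\subset\PP_-$ is defined by requiring that $v$ is also forward good. The set $\PP_+$ consists of the forward good normal words without a cut. Let $\PP^*$ be the set of finite concatenations of words from $\PP$.

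By Lemma \ref{cuts}, factorization into pieces is unique, and the normal words with a cut are exactly the normal words in $\PP_-\PP^*\PP_+$. Their cut times are the junctions of the pieces. By Lemma \ref{massgap}, there are $O(\lambda^ne^{-\kappa n})$ pieces of length $n$. By Lemmas \ref{progress} and \ref{align}, the cut times of a normal word are $(c,Q_0)$-straight, where $Q_0=A(c)C_0$.

The \emph{type} of a normal word $\alpha\in\PP_-\PP^*$ is the set of all forward good normal words $v$ such that $\alpha v$ is normal.

\begin{lemma}\label{types}
There are only finitely many types.
\end{lemma}
\begin{proof}
Let $A=A(c)$. We claim that for a forward good normal word $v$, the word $\alpha v$ fails to be normal if and only if some $x\in B(2AQ_0)$ satisfies one of the following conditions.
\begin{enumerate}
\item[a)] $|\alpha x|+|x^{-1}v|<|\alpha|+|v|$.
\item[b)] $|\alpha x|=|\alpha|$, $|x^{-1}v|=|v|$, and the normal word of $\alpha x$ precedes $\alpha$.
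\end{enumerate}
These conditions involve $\alpha$ only through finitely many data, so the claim implies the lemma.

Each condition clearly excludes that $\alpha v$ is normal. For the converse, suppose first that the part of $\alpha v$ within $AC_0$ letters of the junction is not geodesic. Then a) holds for a prefix $x$ of $v$. Otherwise the junction is $(c,Q_0)$-straight by Lemmas \ref{progress} and \ref{align}. By Lemma \ref{pass}, the normal word $w$ for the element $\alpha v$ then passes within $AQ_0$ of $\alpha$. If $w$ is shorter than $\alpha v$, this gives a). If the two words have the same length, then the prefix of $w$ of length $|\alpha|$ represents an element $\alpha x$ with $|x|\leq 2AQ_0$. This prefix differs from $\alpha$, since $v$ is normal and the words $w$ and $\alpha v$ are distinct. So b) holds.
\end{proof}

Let $\alpha$ have type $\sigma$ and let $u\in\PP^*$. By nesting, $\alpha u$ is normal if and only if $u\in\sigma$. In this case the type $\sigma'$ of $\alpha u$ consists of those $v$ with $uv\in\sigma$. It depends only on $\sigma$ and $u$, and we say that $u$ \emph{leads from $\sigma$ to $\sigma'$}.

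A \emph{finite memory} is a function $\chi$ with finitely many values, defined on the normal words in $\PP^*$, such that $\chi(ub)$ is determined by $\chi(u)$ and $b\in\PP$. A sequence has \emph{exact growth} if it equals $a(n)\lambda^n+O(\lambda^ne^{-\kappa n})$ for a periodic function $a$, which may vanish.

\begin{proposition}\label{count}
The sequence $s_n$ has exact growth. For a finite memory $\chi$, a value $\mu$ of $\chi$ and types $\sigma,\sigma'$, the same is true for the number of words $u\in\PP^*$ of length $n$ with $\chi(u)=\mu$ which lead from $\sigma$ to $\sigma'$.
\end{proposition}
\begin{proof}
Consider the directed graph whose vertices are the pairs of a type and a value of $\chi$ which can be reached from $\sigma$. Its edges are labelled by the pieces $b\in\PP$ which lead from one pair to another. Let $\MM(z)$ be the finite matrix whose entries are the sums of $z^{\ell(b)}$ over the edges between two given vertices. By Lemma \ref{massgap}, $\MM$ is holomorphic in a disc of radius bigger than $1/\lambda$, and $\MM(0)=0$.

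The numbers in question are the coefficients of an entry of $\sum_k\MM(z)^k$. Every entry of this sum counts distinct normal words, so its $n$-th coefficient is at most $s_n$. Hence the sum converges for $|z|<1/\lambda$, and the spectral radius of $\MM(1/\lambda)$ is at most one. The sum equals $(I-\MM(z))^{-1}$, which is meromorphic in the larger disc.

Let $\zeta/\lambda$ be a pole with $|\zeta|=1$. For some strongly connected component of the graph, the corresponding block $\MM_0(\zeta/\lambda)$ has the eigenvalue $1$. Its entries are bounded in absolute value by those of the irreducible nonnegative matrix $\MM_0(1/\lambda)$. By Wielandt's theorem (Theorem 8.4.5 of \cite{HJ13}), the two matrices are then conjugate by a diagonal matrix with entries $d_i$ of modulus one. This forces $\zeta^{\ell(b)}=d_i/d_j$ for every edge $b$ from $i$ to $j$ in the component. Multiplying along a cycle shows that $\zeta$ is a root of unity.

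Now take $\chi$ constant, and use all types as vertices. The factorization into pieces gives
\begin{equation}\label{series}
F(z):=\sum_ns_nz^n=F_0(z)+\mathbf v_-(z)^{t}(I-\MM(z))^{-1}\mathbf v_+(z).
\end{equation}
Here $F_0$ counts the normal words without a cut, and the vectors $\mathbf v_\pm$ count the pieces in $\PP_\pm$. All three are holomorphic in a disc of radius bigger than $1/\lambda$. As $s_n$ is submultiplicative, $s_n\geq\lambda^n$. So $F$ has a pole at $1/\lambda$, of some order $m\geq 1$. Lemma \ref{insertion} with $k=1$ yields
\[\sum_{i=0}^ns_is_{n-i}\leq C(n+1)\#B(n),\quad\text{hence}\quad F(x)^2\leq C\frac{d}{dx}\frac{xF(x)}{1-x}\]
for $0<x<1/\lambda$. Thus $2m\leq m+1$, and $m=1$.

All the series under consideration are therefore $O((1-\lambda|z|)^{-1})$ for $|z|<1/\lambda$. So their poles on the circle $|z|=1/\lambda$ are simple. After subtracting the principal parts at these poles, we are left with functions which are holomorphic in a larger disc. The proposition follows.
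\end{proof}

Since $s_n\geq\lambda^n$, this proves the first part of the theorem. From now on we freely use the bound $s_n\leq C\lambda^n$. For the second part we need one particular memory.

\begin{lemma}\label{memory}
For every $r$ there is a finite memory $\chi$ such that $\chi(u)$ determines the numbers $|e^{-1}ue'|-|u|$ for $e,e'\in B(r)$, as well as the partially defined map $e\mapsto u^{-1}eu$ from $B(r)$ to $B(r)$.
\end{lemma}
\begin{proof}
Let $u=b_1\cdots b_k$ be normal, with $b_l\in\PP$, and put $u_l=b_1\cdots b_l$. The junctions of the pieces are $(c,Q_0)$-straight. By Lemma \ref{pass}, a geodesic $\gamma$ from $B(r)$ to $uB(r)$ passes within $A(Q_0+r)$ of every $u_l$. Hence there is $r'\geq r$, depending only on $r$, such that $\gamma$ is in $u_lB(r')$ at the time $\min\{\ell(u_l),\ell(\gamma)\}$.

For $e,e'\in B(r')$ let $D_u(e,e')$ be the minimum of
\[\sum_{l=1}^k\bigl(|e_{l-1}^{-1}b_le_l|-|b_l|\bigr)\]
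over all $e_l\in B(r')$ with $e_0=e$ and $e_k=e'$. This is an integer in $[-2r',2r']$. For $e,e'\in B(r)$ it equals $|e^{-1}ue'|-|u|$, by the choice of $r'$.

Let $\phi_u$ be the composition of the partially defined maps $e\mapsto b_l^{-1}eb_l$ of $B(r')$. If $e$ and $u^{-1}eu$ lie in $B(r)$, then the path labelled $u$ which starts at $e$ is a geodesic from $B(r)$ to $uB(r)$. So $u_l^{-1}eu_l\in B(r')$ for all $l$, and $\phi_u(e)=u^{-1}eu$. Thus $\chi(u)=(D_u,\phi_u)$, with an extra value for the empty word, is as required.
\end{proof}

\section{Axes and weights}

Periodic orbits of a flow are counted by integrating along them. A conjugacy class has no preferred closed geodesic in general, and the goal of this section is to find a substitute.

Throughout the section, $g\in G$ admits a $g$-periodic path $p$, with period $m$, for which the time $0$ is $(c',Q)$-straight for some $c'$ and $Q$. We put $A=A(c')$ and $R=AQ$. The \emph{stable length} $\tau=\tau(g)=\lim|g^k|/k$ is positive, and $d(y,g^ky)\geq k\tau$ for all $y$ and all $k\geq 1$. Define the \emph{axis}
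\[\Ax(g)=\{y\in G\mid d(y,g^ky)=k\tau\text{ for some }k\geq 1\}.\]
For such $y$ and $k$, the translates under $\langle g^k\rangle$ of a geodesic from $y$ to $g^ky$ form a biinfinite geodesic contained in $\Ax(g)$. We call it a \emph{line}.

\begin{lemma}\label{lines}
The axis is not empty, and every line meets $B(p_0,R)$.
\end{lemma}
\begin{proof}
A line stays at bounded distance from $p$, so the second statement follows from Lemma \ref{pass}. For the first, let $g'=g^l$ with $lm\geq A(Q+R)$. By repeated use of Lemma \ref{pass}, a geodesic from $p_0$ to $(g')^kp_0$ meets the balls $(g')^iB(p_0,R)$, $0<i<k$, in their natural order. Give the complete directed graph on $B(p_0,R)$, loops included, the edge weights $d(e,g'e')$. Let $\tau'$ be the least mean weight of a cycle. A walk with $k$ edges has weight at least $k\tau'-C$, so $l\tau\geq\tau'$. If $y$ lies on a cycle with $k$ edges and mean weight $\tau'$, then $d(y,g^{kl}y)\leq k\tau'\leq kl\tau$. Thus $y\in\Ax(g)$.
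\end{proof}

For $y\in\Ax(g)$ and $z\in G$ define
\[H(y,z)=\lim_{l\to\infty}\bigl(d(y,g^{l!}z)-l!\,\tau\bigr).\]
Then $H(y,\cdot)$ is the Busemann function of the backward ray of any line through $y$. In particular the limit exists, and $H(y,\cdot)$ is integer valued, $1$-Lipschitz and zero at $y$. The function $H$ is invariant under the centralizer $Z(g)$, and it satisfies the triangle inequality. For sufficiently divisible $k$ we have $H(y,g^kz)=H(y,z)+k\tau$ for all $z$. As $H(y,\cdot)$ is $1$-Lipschitz, it therefore increases by exactly one at each step of every line. Together with Lemma \ref{lines} this gives
\begin{equation}\label{level}
d(z,p_0)\leq|H(y,z)-H(y,p_0)|+2R\qquad(y,z\in\Ax(g)).
\end{equation}

Call $y,z\in\Ax(g)$ \emph{equivalent} if $H(y,z)+H(z,y)=0$. This is an equivalence relation, and points on a common line are equivalent. If $y$ and $z$ are equivalent, then $H(y,\cdot)$ and $H(z,\cdot)$ differ by a constant. Hence each equivalence class is canonically partitioned into the \emph{levels} of any of these functions. Every integer value occurs, and the levels are finite by (\ref{level}). By Lemma \ref{lines}, the number $\nu$ of equivalence classes is at most $\#B(R)$. Define
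\[w_g(y)=\frac{1}{\nu\cdot\#(\text{level of }y)}\quad\text{for }y\in\Ax(g),\]
and $w_g(y)=0$ otherwise. This function is invariant under $Z(g)$. For sufficiently divisible $k$, the element $g^k$ preserves each class and shifts its levels by $k\tau$. Summing over $\langle g^k\rangle\backslash G$ and dividing by $k$ gives
\begin{equation}\label{mass}
\sum_{y\in\langle g\rangle\backslash G}w_g(y)=\tau.
\end{equation}

Let $\iota(g)$ be the number of elements of finite order in $Z(g)$. They lie in distinct cosets of $\langle g\rangle$. We call $g$ \emph{primitive} if $[Z(g):\langle g\rangle]=\iota(g)$.

\begin{lemma}\label{central}
\begin{enumerate}
\item $\nu!\,\tau\in\Z$ and $0\leq|[g]|-\tau\leq 8R$.
\item The index of $\langle g\rangle$ in $Z(g)$ is finite. Elements of finite order in $Z(g)$ move $p_0$ by at most $8R$.
\item If $g$ is not primitive, then $g=x^lx'$ with $2\leq l\leq\nu!\,\tau$, where $d(p_0,xp_0)\leq\tau/2+8R$ and $d(p_0,x'p_0)\leq 8R$.
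\end{enumerate}
\end{lemma}
\begin{proof}
Fix $y\in\Ax(g)\cap B(p_0,R)$. Every $z\in\Ax(g)$ is equivalent to a point of $B(p_0,R)$, and therefore
\[0\leq H(y,z)+H(z,y)\leq 4R.\]
For $x\in Z(g)$ the sequence $H(y,x^ly)$ is subadditive. Let $\vartheta(x)=\lim H(y,x^ly)/l$. The displayed inequality shows that $\vartheta(x^{-1})=-\vartheta(x)$, and then that $\vartheta(x)\leq H(y,xy)\leq\vartheta(x)+4R$. By (\ref{level}),
\begin{equation}\label{move}
d(p_0,xp_0)\leq|\vartheta(x)|+8R.
\end{equation}
Moreover, $\vartheta(x^lg^k)=l\vartheta(x)+k\tau$ for $k,l\in\Z$. The element $x^{\nu!}$ preserves the class of $y$ and shifts its levels by an integer, so $\nu!\,\vartheta(x)\in\Z$.

Taking $x=g$ gives (1). Each coset of $\langle g\rangle$ contains an element with $|\vartheta|\leq\tau/2$, so the index is finite by (\ref{move}). It also follows from (\ref{move}) that $\vartheta(x)=0$ if and only if $x$ has finite order. This proves (2).

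If $g$ is not primitive, then $\vartheta(Z(g))\not\subset\tau\Z$. Choose $x$ such that $\vartheta(x)$ is positive and minimal. Then $\tau=l\vartheta(x)$ for an integer $l$ with $2\leq l\leq\nu!\,\tau$, and $x'=x^{-l}g$ satisfies $\vartheta(x')=0$. Now (3) follows from (\ref{move}).
\end{proof}

For a conjugate $h$ of $g$ define the \emph{weight} $W(h)=\iota(h)w_h(1)$. The map $y\mapsto y^{-1}gy$ identifies $Z(g)\backslash G$ with the conjugacy class $[g]$, and $w_g(y)=w_{y^{-1}gy}(1)$. So (\ref{mass}) gives
\begin{equation}\label{total}
\sum_{h\in[g]}W(h)\leq\tau(g),\quad\text{with equality if $g$ is primitive.}
\end{equation}

\section{Proof of the theorem}

It remains to prove the second part. We show that for most $h$, the weight $W(h)$ can be read off from the two ends of the normal word of $h$ and a finite memory of its middle part. Proposition \ref{count} then allows us to sum the weights.

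For $h\neq 1$, let $p(h)$ be the $h$-periodic path with $p_0=1$ which repeats the normal word of $h$. Let $\delta>0$ be a small constant, to be fixed in the next two lemmas, and let $T$ be a large integer.

\begin{definition}
An element $h$ with $|h|\geq 5T$ is \emph{$T$-nice} if its normal word has the form $\alpha u\omega$ with the following properties.
\begin{enumerate}
\item[(N1)] The word $\alpha$ ends at the first cut time not smaller than $T$, the word $\omega$ begins at the last cut time not bigger than $|h|-T$, and $\ell(\alpha),\ell(\omega)\leq 2T$.
\item[(N2)] Every prefix $\alpha'$ of $\alpha$ and every suffix $\omega'$ of $\omega$ satisfy
\begin{gather*}
\|\alpha'\|\geq c\,\ell(\alpha')-\delta T,\qquad\|\omega'\|\geq c\,\ell(\omega')-\delta T,\\
|\omega'\alpha'|\geq\ell(\omega')+\ell(\alpha')-\delta T.
\end{gather*}
\end{enumerate}
\end{definition}

By Lemma \ref{cuts}, once $\alpha u\omega$ is normal with $\alpha\in\PP_-\PP^*$, $u\in\PP^*$ and $\omega\in\PP^*\PP_+$, these conditions only concern the pair $(\alpha,\omega)$. There are at most $e^{CT}$ such pairs. Put $c_1=c/4$.

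\begin{lemma}\label{nice}
There is $Q_1\geq Q_0$ such that the following holds for small $\delta$ and large $T$. If $h=\alpha u\omega$ is $T$-nice, then for the path $p(h)$ the times $\ell(\alpha)$ and $\ell(\alpha u)$ are $(c_1,Q_1)$-straight, and the time $0$ is $(c_1,A(c)\delta T)$-straight.
\end{lemma}
\begin{proof}
By (N2) and Lemma \ref{align}, the junction of the word $\omega\alpha$ is $(c,A(c)\delta T)$-straight for this word. Assume $A(c)\delta\leq c/2$, and recall that $\ell(\alpha),\ell(\omega)\geq T$. Together with Lemma \ref{progress}, this shows that every prefix and every suffix $v$ of $\omega\alpha$ satisfies $\|v\|\geq\frac c2\ell(v)-C_0$. By Lemma \ref{progress}, the same holds for $u$.

The path $p(h)$ is an alternating concatenation of the words $u$ and $\omega\alpha$, and it is geodesic within $T$ steps of each of their junctions. By Lemma \ref{align}, chords which end and begin at such a junction, and come from the two adjacent words, have overlap at most $\beta=A(c/2)C_0$. For large $T$, the chord of each full word $v=u$ or $v=\omega\alpha$ is longer than $c_1\ell(v)+2\beta$. In a tree, a concatenation of segments with consecutive overlaps at most $\beta$, whose inner segments are longer than $2\beta$, loses at most $2\beta$ in length at each junction. This proves the first assertion, with $Q_1$ independent of $\delta$ and $T$.

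An interval of times containing $0$ either contains one of these junctions or lies in a single copy of $\omega\alpha$. This gives the second assertion.
\end{proof}

Put $A=A(c_1)$ and $R_1=AQ_1$, and let $\chi$ be the memory from Lemma \ref{memory} for the radius $8R_1$. Section 5 applies to every nice element. Whenever an element admits a periodic path with a $(c_1,Q_1)$-straight time, Lemma \ref{central} shows that the weights on its conjugacy class are bounded by $\#B(8R_1)$. It also shows that $|[h]|-\tau(h)$ lies in a fixed finite set $J\ni 0$ of nonnegative rational numbers.

\begin{lemma}\label{local}
Let $\delta$ be small and $T$ large. For a $T$-nice element $h=\alpha u\omega$, the numbers $W(h)$, $|h|-\tau(h)$ and $|h|-|[h]|$ depend only on $\alpha,\omega$ and $\chi(u)$. Moreover, $|h|-|[h]|\leq T$.
\end{lemma}
\begin{proof}
Let $r=2A\,A(c)\delta T$. For small $\delta$ and large $T$ we have $T\geq A(Q_1+\max\{r,R_1\})$ and $T\geq r$. Let $y,y'\in B(r)$ and $k\geq 1$. By Lemma \ref{nice} and repeated use of Lemma \ref{pass}, a geodesic from $y$ to $h^ky'$ meets the balls of radius $R_1$ about
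\[\alpha,\ \alpha u,\ h\alpha,\ h\alpha u,\ \dots,\ h^{k-1}\alpha,\ h^{k-1}\alpha u\]
in this order. Its length is thus the minimum of the lengths of the broken geodesics with vertices in these balls. Therefore all the numbers
\begin{equation}\label{data}
d(y,h^ky')-k|h|\qquad(y,y'\in B(r),\ k\geq 1)
\end{equation}
are determined by $\alpha,\omega$ and $\chi(u)$.

The numbers (\ref{data}) determine $|h|-\tau(h)$, the set $\Ax(h)\cap B(r)$ and the restriction of $H$ to this set. Now we use that the time $0$ is $(c_1,A(c)\delta T)$-straight. By Lemma \ref{lines}, every equivalence class meets $B(r)$. If $1\in\Ax(h)$, then by (\ref{level}) its level is contained in $B(r)$. Hence (\ref{data}) determines $w_h(1)$. By Lemma \ref{minimal}, it also determines $|h|-|[h]|$, and this number is at most $r$.

Finally, let $x\in Z(h)$ have finite order. Apply Lemma \ref{central} at the times $\ell(\alpha)$ and $\ell(\alpha u)$. It shows that $e=\alpha^{-1}x\alpha$ and $u^{-1}eu$ lie in $B(8R_1)$. So $\iota(h)$ is the number of $e\in B(8R_1)$ of finite order with
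\[u^{-1}eu=(\omega\alpha)e(\omega\alpha)^{-1}\in B(8R_1).\]
This number is determined by $\alpha,\omega$ and $\chi(u)$ as well.
\end{proof}

From now on $\delta$ is fixed, $T$ is large and $n\geq 5T$.

\begin{lemma}\label{notnice}
There is $\delta'\in(0,\delta]$ such that the number of elements $h$ with $|[h]|=n$ and $|h|\leq n+\delta'T$ which are not $T$-nice is $O(\lambda^ne^{-\kappa T})$.
\end{lemma}
\begin{proof}
The last inequality in (N2) holds for such $h$, since
\[|[h]|\leq|h|-\ell(\omega')-\ell(\alpha')+|\omega'\alpha'|.\]
If one of the other two fails, then the normal word of $h$ has a prefix or suffix $v$ with $\ell(v)>\delta T$ and $\|v\|\leq\epsilon\,\ell(v)$. If (N1) fails, then either the word has no cut, or it has a piece of length at least $T$ which begins within $T$ letters of its start or ends within $T$ letters of its end. By Proposition \ref{gap}, Lemma \ref{massgap} and the bound $s_i\leq C\lambda^i$, these cases account for $O(\lambda^{l}e^{-\kappa_0T})$ elements of length $l$, for some $\kappa_0>0$. Sum over $n\leq l\leq n+\delta'T$, with $\delta'\log\lambda<\kappa_0$.
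\end{proof}

Call a conjugacy class \emph{regular} if it contains a primitive element $g$ with $|g|=|[g]|$ for which $p(g)$ has a $(c_1,Q_1)$-straight time. Take $T=\lfloor n/5\rfloor$ in Lemmas \ref{nice} and \ref{notnice}. They show that all but $O(\lambda^ne^{-\kappa n})$ elements with $|g|=|[g]|=n$ have such a straight time. By the third part of Lemma \ref{central}, the non-primitive ones among them lie in $O(n\lambda^{n/2})$ classes. Hence
\begin{equation}\label{irregular}
\#\{\text{irregular classes of length }n\}=O(\lambda^ne^{-\kappa n}).
\end{equation}

For $j\in J$, let $X_j(n)$ be the sum of $W(h)$ over all $h$ in regular classes with $|[h]|=n$ and $\tau(h)=n-j$. By (\ref{total}) and (\ref{irregular}),
\begin{equation}\label{reduction}
N_n=\sum_{j\in J}\frac{X_j(n)}{n-j}+O(\lambda^ne^{-\kappa n}).
\end{equation}
Let $X_j^T(n)$ be the sum of $W(h)$ over all $T$-nice $h$ with $|[h]|=n$ and $\tau(h)=n-j$.

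\begin{lemma}\label{compare}
$X_j(n)-X_j^T(n)=O(\lambda^ne^{-\kappa T})$.
\end{lemma}
\begin{proof}
By (\ref{total}) and (\ref{irregular}), irregular classes contribute $O(\lambda^ne^{-\kappa n})$ to $X^T_j(n)$. Call $h$ \emph{long} if $|h|>|[h]|+\delta'T$. The weights are bounded, so by Lemma \ref{notnice} it suffices to estimate the total weight of the long elements in regular classes of length $n$.

For each such class choose $g$ as in the definition of regularity, and let $p=p(g)$. Put $Q=\delta'T/4A$, which exceeds $Q_1$ for large $T$. Call a time \emph{bad} if it is not $(c_1,Q)$-straight for $p$, and let $b(g)$ be the number of bad times modulo $n$.

Fix $y\in\Ax(g)$. The function $t\mapsto H(y,p_t)$ assumes every integer value. If $t$ is not bad, apply (\ref{level}) at the time $t$. It shows that every $z\in\Ax(g)$ with $H(y,z)=H(y,p_t)$ lies within $2AQ$ of $p_t$, and so $z^{-1}gz$ is not long. Thus for sufficiently divisible $k$, each equivalence class has at most $k\,b(g)$ levels modulo $g^k$ which contain a point $z$ with $z^{-1}gz$ long. As in the proof of (\ref{total}), the long elements of $[g]$ therefore have total weight at most $b(g)$.

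It remains to sum $b(g)$ over the classes. A bad time lies in an interval $[i,i+l]$ with $\rho(p_i,p_{i+l})<c_1l-Q$. In particular $l>Q$. This interval contains no $(c_1,Q_1)$-straight time, so $l<n$. Hence $p_i^{-1}gp_i=vv'$ with $|v|=l$, $|v'|=n-l$ and $\|v\|\leq\epsilon l$. By Proposition \ref{gap}, there are $O(\lambda^ne^{-\kappa l})$ elements of this form.

Each of them arises from boundedly many $i$ modulo $n$. Indeed, the points $p_0,\dots,p_{n-1}$ lie in distinct orbits of $\langle g\rangle$, because $|[g]|=n$ and $2\tau(g)>n$, and the index $[Z(g):\langle g\rangle]=\iota(g)$ is bounded. Consequently
\[\sum_{[g]}b(g)\leq C\lambda^n\sum_{l>Q}(l+1)e^{-\kappa l},\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of the second part of the theorem]
Sort the $T$-nice elements $h=\alpha u\omega$ according to $\alpha$, $\omega$, $\chi(u)$ and the type of $\alpha u$. The word $\alpha u\omega$ is normal if and only if $u$ leads from the type of $\alpha$ to a type which contains $\omega$. By Lemma \ref{local}, these data determine $W(h)$ and $|[h]|-\tau(h)$. They also determine the length of $u$ for which $|[h]|=n$, and this length is $n+O(T)$. Apply Proposition \ref{count} to each of the at most $e^{CT}$ choices of the data. We obtain
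\[X_j^T(n)=c_j^T(n)\lambda^n+O(e^{CT}\lambda^ne^{-\kappa n}),\]
where $c_j^T$ is periodic. Its period $P$ can be chosen independently of $T$, since the memory $\chi$ does not depend on $T$.

Together with Lemma \ref{compare}, this shows that for a sufficiently small $\delta''>0$,
\[X_j(n)\lambda^{-n}=c_j^T(n)+O(e^{-\kappa T})\quad\text{whenever }T\leq\delta''n.\]
For $n'\geq n$ with $n'\equiv n$ modulo $P$, use this estimate for both $n$ and $n'$ with $T=\lfloor\delta''n\rfloor$. We conclude that $X_j(n)\lambda^{-n}$ converges exponentially fast along each residue class modulo $P$. Thus
\[X_j(n)=c_j(n)\lambda^n+O(\lambda^ne^{-\kappa n})\]
for a periodic function $c_j\geq 0$. By (\ref{reduction}), this is the asserted formula.

It remains to see that $c_0\not\equiv 0$. As $F$ has a pole at $1/\lambda$, equation (\ref{series}) shows that the spectral radius of $\MM(1/\lambda)$ equals one. So there is a type $\sigma$ such that $\sum\lambda^{-\ell(u)}=\infty$, where $u$ runs through the nonempty words in $\PP^*$ which lead from $\sigma$ to $\sigma$.

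All powers of such a word $u$ are normal. Hence $\tau(u)=|[u]|=|u|$ and $1\in\Ax(u)$. By Lemmas \ref{progress} and \ref{align}, the time $0$ is $(c_1,Q_1)$-straight for $p(u)$. By Lemma \ref{lines} and (\ref{level}), $W(u)$ is then bounded from below by a positive constant. By (\ref{total}) and (\ref{irregular}), the words $u$ of length $n$ in irregular classes have total weight $O(\lambda^ne^{-\kappa n})$. It follows that $\sum_nX_0(n)\lambda^{-n}=\infty$, and therefore $c_0\not\equiv 0$.
\end{proof}

{\bf Remark:} By Lemma \ref{central}, all nontrivial powers of an element of a regular class have virtually cyclic centralizers. In ${\rm Mod}(\Sigma)$, an element of infinite order which is not pseudo-Anosov has a nontrivial power whose centralizer contains $\Z^2$. So regular classes are pseudo-Anosov. By (\ref{irregular}), the second part of the theorem therefore also holds for the number of pseudo-Anosov conjugacy classes of word length $n$.

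\end{document}
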